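\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\DDiv}{\mathbf{Div}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Surfaces with the same reduction]{On plurigenera and multiple fibers of algebraic surfaces with the same reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under reduction modulo $p$, the plurigenera of a surface may jump and the multiple fibers of an elliptic fibration may merge. We show that the reduction nevertheless determines the original ones. Two complex projective surfaces joined by smooth projective families in arbitrary characteristics have the same plurigenera. If they are not of general type and $\chi(\calO)\neq 0$, then they are deformation equivalent as complex manifolds. The condition on $\chi(\calO)$ cannot be removed.
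\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

By a surface we mean a smooth connected projective surface over an algebraically closed field. Iitaka \cite{I} proved that the plurigenera of complex surfaces are invariant under deformation. The essential case is that of Kodaira dimension one, where they are governed by the multiple fibers of the elliptic fibration. In positive and mixed characteristic, multiple fibers can merge. For example, an elliptic fibration on a complex Enriques surface has two double fibers, whereas on a singular or supersingular Enriques surface in characteristic 2 it has a single wild one (Bombieri and Mumford \cite{BM}). Katsura and Kond\=o \cite{KK} used the resulting restrictions to decide which of the seven complex types of Enriques surfaces with finite automorphism group survive in characteristic 2. The classification of these surfaces was continued in \cite{Ma}, \cite{KKM}.

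For elliptic surfaces in general, Katsura and Ueno \cite{KU} showed that the Kodaira dimension is constant in smooth families, but that the plurigenera can jump when wild fibers appear. Later work compares the plurigenera of the generic and the special fiber. Suh \cite{S} found jumps for surfaces of general type, and Egbert and Hacon \cite{EH} proved invariance of sufficiently divisible plurigenera in many cases. Brivio \cite{Br} showed that even this fails for elliptic surface pairs.

We ask a different question: {\it can two complex surfaces with different plurigenera, or two complex elliptic surfaces of different deformation types, have the same smooth reduction modulo $p$\,?}

More generally, consider the equivalence relation on surfaces generated by being geometric fibers of one smooth projective morphism over a connected noetherian scheme. We call it {\it deformation equivalence over ${\bf Z}$}. Two liftings of one surface are equivalent in this sense, however ramified their base rings are. We may also pass through families in characteristic $p$, and through several primes in turn. Our results are collected in Table \ref{Table1}.

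\begin{table}[!htb]
{\small
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
 & $\kappa=-\infty$ & $K3$, Enriques, & bielliptic & $\kappa=1$, & $\kappa=1$, & $\kappa=2$\\
 & & abelian & & $\chi>0$ & $\chi=0$ & \\
\hline
plurigenera & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$\\
\hline
deformation type & $\bigcirc$ & $\bigcirc$ & -- & $\bigcirc$ & $\times$ & --\\
\hline
\end{tabular}}
\medskip
\caption{}\label{Table1}
\end{table}

\noindent
Here $\bigcirc$ indicates that the invariant agrees for any two complex surfaces which are deformation equivalent over ${\bf Z}$ (Theorems \ref{pluri}, \ref{defo}), and $\times$ indicates a counterexample (Theorem \ref{example}). We do not settle the two entries marked by a dash.

The central result is Theorem \ref{main}, which holds in every characteristic. If two minimal surfaces of Kodaira dimension one without wild fibers are deformation equivalent over ${\bf Z}$, then their base curves have the same genus and their multiple fibers have the same multiplicities. Nothing is assumed on the surfaces in between. In particular, all ways of splitting the wild fibers of such a surface into tame ones, by a projective deformation or lifting, give the same multiplicities.

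Some invariants of a surface were already known to depend only on its reduction. Joe and Kim \cite{JK} observed that simply connected complex surfaces with isomorphic reductions at an odd prime are homeomorphic. Li \cite{Li} noted that the reduction determines the Hodge numbers of a surface, and showed that this fails for threefolds. Invariants of this kind do not detect the multiplicities. For instance, take elliptic surfaces over ${\bf P}^1$ with $\chi=1$ and multiplicities
$$(2,2,2,2,8,8,8) \quad \text{and}\quad (4,4,4,4,4,8).$$
They have the same Hodge numbers, the same divisibility of the canonical class in $\Num$, and the same order of $H_1(X,{\bf Z})$. Neither has a nontrivial Galois \'etale cover of odd degree. But their bigenera are $6$ and $5$, so by Theorem \ref{pluri} they have no common reduction, even in characteristic 2.

The idea comes from four-manifold topology. Friedman and Morgan \cite{FM2}, \cite{FM3} and Brussee \cite{B} read off the multiplicities from the Seiberg--Witten invariants. D\"urr, Kabanov and Okonek \cite{DKO} defined algebraic versions of these invariants for complex surfaces, as virtual numbers of effective divisors. Over ${\bf C}$, formula (\ref{formula}) below is known from these works. Our contribution is to carry this count through characteristic $p$, where it recovers the multiplicities hidden in the wild fibers. The argument needs neither a description of wild fibers nor a specialization of the fibration.

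The paper is organized as follows. Section \ref{sec2} collects facts on families of surfaces and on genus one fibrations. In section \ref{sec3} we define the virtual number of divisors and prove its invariance. In section \ref{sec4} we compute it for fibrations without wild fibers and prove Theorem \ref{main}. Section \ref{sec5} treats complex surfaces. Appendix \ref{app} contains the counterexample with $\chi=0$.

\section{Preliminaries}\label{sec2}

For a surface $X$ we write $\chi(X)=\chi(\calO_X)$ and $P_n(X)=h^0(X,nK_X)$. We denote by $\Num(X)$ the group of divisors modulo numerical equivalence $\equiv$.

Let $R$ be a complete discrete valuation ring with algebraically closed residue field, and let $\calX\to\Spec R$ be a smooth projective family of surfaces. We denote its geometric generic fiber by $X_\eta$ and its special fiber by $X_0$, and we call $X_0$ a {\it specialization} of $X_\eta$.

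Two points of a connected noetherian scheme are joined by a finite chain of specializations and generizations. Each step of the chain is dominated by a ring $R$ as above (\cite{EGA}, II, 7.1.7 and $0_{\rm III}$, 10.3.1). Hence a quantity is invariant under deformation equivalence over ${\bf Z}$ as soon as it is preserved by specialization and by extension of the algebraically closed ground field. This applies to $\chi$, $K^2$ and the Betti numbers. Extension of the ground field will never cause any difficulty, so we only discuss specializations.

\begin{prop}\label{minimal}{\rm (Katsura and Ueno \cite{KU}, \S 9)}
We have $\kappa(X_\eta)=\kappa(X_0)$. If $\kappa(X_0)\geq 0$, then the minimal model of $X_0$ is a specialization of the minimal model of $X_\eta$.
\end{prop}

We recall the reason. A $(-1)$-curve $E$ on $X_0$ lifts to a relative $(-1)$-curve $\mathcal E$ on $\calX$, which can be contracted. The new family is again projective, because $H+(H\cdot E)\mathcal E$ descends to an ample divisor if $H$ is ample. After finitely many steps the special fiber is minimal. If $\kappa(X_0)\geq0$, the canonical divisor is then nef on both fibers, and $\kappa$ is determined by $K^2$ and $K\cdot H$. If $\kappa(X_0)=-\infty$, one uses semicontinuity.

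Now let $f:X\to B$ be a relatively minimal elliptic or quasi-elliptic fibration over a curve of genus $g$. Let $F$ be a fiber and let $m_1F_1,\ldots,m_kF_k$ $(m_i\geq 2)$ be the multiple fibers. We call $f$ {\it tame} if $R^1f_*\calO_X$ is torsion free, that is, if $f$ has no wild fibers. This always holds in characteristic 0. The {\it type} of a tame fibration is
$$(g,\ \chi(X);\ m_1,\ldots,m_k),$$
where the order of the $m_i$ is ignored.

\begin{prop}\label{tame}{\rm (Mumford \cite{Mu}, Bombieri and Mumford \cite{BM}; see also \cite{KU}, \S 1)}
Assume that $f$ is tame, and write $R^1f_*\calO_X=L^{-1}$.

$({\rm i})$ We have $\deg L=\chi(X)$ and $\omega_X\cong f^*(\omega_B\otimes L)\otimes\calO_X(\sum(m_i-1)F_i)$.

$({\rm ii})$ The line bundle $\calO_{F_i}(F_i)$ has order exactly $m_i$.

$({\rm iii})$ A nontrivial line bundle on $F_i$ which has degree $0$ on every component has $H^0=H^1=0$.
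\end{prop}

In particular $K_X\equiv rF$, where
\begin{equation}\label{dr}
r=d+\sum_{i=1}^k\Big(1-\frac1{m_i}\Big),\qquad d=2g-2+\chi(X).
\end{equation}
We have $\kappa(X)=1$ if and only if $r>0$. A minimal surface of Kodaira dimension one has a unique genus one fibration. If it is tame, we speak of the type of the surface.

\section{The virtual number of divisors}\label{sec3}

Let $\calX\to T$ be a smooth projective family of surfaces, where $T$ is the spectrum of an algebraically closed field or of a ring $R$ as in section \ref{sec2}. Let $\Div(\calX/T)$ be the scheme of relative effective Cartier divisors, the empty divisor included. It is open and closed in the Hilbert scheme (Koll\'ar \cite{Ko}, I.1.13). Therefore each part with fixed Hilbert polynomial is projective over $T$.

This scheme is usually not flat over $T$. We correct this by using its derived structure, for which we need two standard facts.

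\begin{itemize}
\item[(a)] The derived mapping stack ${\rm Map}_T(\calX,[{\bf A}^1/{\bf G}_m])$ parametrizes pairs $(N,s)$ of a line bundle and a section. It is a derived algebraic stack locally of finite presentation over $T$, and its formation commutes with derived base change. Its relative tangent complex at $(N,s)$ is the derived direct image of the complex $[\calO\stackrel{s}{\to}N]$ placed in degrees $-1,0$. See Halpern-Leistner and Preygel \cite{HP}, \S 5.1.

\item[(b)] A derived scheme locally of finite presentation over $T$, whose tangent complex is perfect of amplitude $[0,1]$, is Zariski locally the derived zero locus of finitely many functions on a smooth $T$-scheme. That is, its structure sheaf is locally their Koszul complex. See Khan and Rydh \cite{KR}, \S 2.3.
\end{itemize}

Let $\DDiv(\calX/T)$ be the open substack of the stack in (a) on which $s$ does not vanish identically on any geometric fiber. Its classical truncation is $\Div(\calX/T)$, so it is a derived scheme. Its tangent complex at a divisor $D$ on a geometric fiber is
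\begin{equation}\label{tangent}
R\Gamma(D,\calO_D(D)).
\end{equation}
Since $\dim D\leq 1$, (b) applies. Thus the homology sheaves $\pi_i\calO$ of the structure sheaf are coherent sheaves on $\Div(\calX/T)$, and locally only finitely many of them are nonzero.

For a surface $X$ and a class $\beta\in\Num(X)\otimes{\bf Q}$, let $\Div_\beta(X)$ be the open and closed subscheme of $\Div(X)$ consisting of the divisors $D\equiv\beta$. It is projective, and it is empty unless $\beta\in\Num(X)$. We define the {\it virtual number of divisors} in the class $\beta$ by
$$I(X,\beta)=\sum_{i\geq0}(-1)^i\,\chi\big(\Div_\beta(X),\pi_i\calO\big)\in{\bf Z}.$$
For $\beta\neq0$ we put
$$Z(X,\beta;q)=\sum_{x\in{\bf Q},\ x\geq0}I(X,x\beta)\,q^x.$$
This is a formal power series in a fractional power of $q$. For a positive rational number $c$ we have
\begin{equation}\label{scale}
Z(X,c\beta;q)=Z(X,\beta;q^{1/c}).
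\end{equation}

\begin{prop}\label{invariance}
Let $\calX\to\Spec R$ be as in section {\rm \ref{sec2}}, and let $N$ be a line bundle on $\calX$ with classes $N_\eta$, $N_0$ on the two fibers. Then
$$I(X_\eta,xN_\eta)=I(X_0,xN_0)\qquad \text{for all } x\in{\bf Q}.$$
\end{prop}

\begin{proof}
Let $H$ be an ample divisor on $\calX$. By the Hodge index theorem, a divisor $D$ on a geometric fiber is numerically equivalent to $xN$ if and only if
$$(D-xN)\cdot H=0,\qquad (D-xN)^2=0.$$
These numbers are locally constant on $\Div(\calX/R)$. Hence the condition $D\equiv xN$ defines an open and closed derived subscheme ${\bf M}$ of $\DDiv(\calX/R)$. The condition also fixes the Hilbert polynomial, so the classical truncation of ${\bf M}$ is projective over $R$.

It follows that $C=R\Gamma({\bf M},\calO_{\bf M})$ has finitely many nonzero cohomology modules, all finitely generated. As $R$ is a discrete valuation ring, $C$ is quasi-isomorphic to a bounded complex of free modules of finite rank. By (a), the derived geometric fibers of ${\bf M}$ are the corresponding derived schemes for $X_\eta$ and $X_0$. By derived base change, the two numbers in the statement are the Euler characteristics of the two geometric fibers of $C$. Both are equal to the alternating sum of the ranks of the free modules.
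\end{proof}

The following lemma allows us to compute $I(X,\beta)$.

\begin{lemma}\label{euler}
Let $M$ be a connected component of $\Div_\beta(X)$. Let $\calD\subset X\times M$ be the universal divisor and let $\pi:\calD\to M$ be the projection. Assume that $M$ is smooth of dimension $n$ and that $\Ob=R^1\pi_*\calO_\calD(\calD)$ is locally free of rank $n$. Then the contribution of $M$ to $I(X,\beta)$ is $\deg c_n(\Ob)$.
\end{lemma}

\begin{proof}
Locally, the derived structure is given by the Koszul complex of functions $h_1,\ldots,h_l$ on a smooth scheme, which generate the ideal of $M$. Since $M$ is smooth, we can shrink the neighborhood and apply an invertible matrix so that $h_1,\ldots,h_c$ form part of a system of local coordinates and $h_{c+1}=\cdots=h_l=0$.

In this model, the map $\bigwedge^i\pi_1\calO\to\pi_i\calO$ given by multiplication is an isomorphism. So is the map from $\pi_1\calO$ to $\mathcal H^{-1}$ of the cotangent complex restricted to $M$, given by the universal derivation. Both maps are defined globally. By (\ref{tangent}) we obtain $\pi_i\calO\cong\bigwedge^i\Ob^\vee$. The assertion now follows from the Riemann--Roch theorem and the identity
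\[
\sum_i(-1)^i\,{\rm ch}\big({\textstyle\bigwedge^i}\Ob^\vee\big)=c_n(\Ob)\,{\rm td}(\Ob)^{-1}.\qedhere
\]
\end{proof}

\section{Multiple fibers of genus one fibrations}\label{sec4}

In this section the characteristic is arbitrary. Let $B$ be a smooth projective curve and let $B^{(n)}$ be its $n$-th symmetric product. Denote by $\Delta\subset B\times B^{(n)}$ the universal divisor and by $\rho:\Delta\to B^{(n)}$ the projection, which is finite and flat of degree $n$. For a line bundle $N$ on $B$ we put $N^{[n]}=\rho_*(N|_\Delta)$. The following formula is classical.

\begin{lemma}\label{binomial}
We have $\deg c_n(N^{[n]})=\binom{\deg N}{n}$, where the binomial coefficient is regarded as a polynomial in $\deg N$.
\end{lemma}

\begin{proof}
By the Grothendieck--Riemann--Roch theorem, the left hand side is a polynomial in $\deg N$. So we may assume that $\deg N$ is large and choose a section of $N$ with reduced zero scheme $\Sigma$. The zero scheme of the induced section of $N^{[n]}$ is the Hilbert scheme of $n$ points of $\Sigma$. It consists of $\binom{\deg N}{n}$ reduced points.
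\end{proof}

\begin{prop}\label{series}
Let $f:X\to B$ be a tame fibration of type $(g,\chi;m_1,\ldots,m_k)$, and put $d=2g-2+\chi$. Then
\begin{equation}\label{formula}
Z(X,F;q)=(1-q)^d\prod_{i=1}^k\frac{1-q}{1-q^{1/m_i}}.
\end{equation}
\end{prop}

\begin{proof}
Let $D$ be an effective divisor with $D\equiv xF$. Since $D\cdot F=0$, it is contained in fibers. Since $D^2=0$, Zariski's lemma shows that it is a sum of rational multiples of fibers. Therefore $D$ can be written uniquely as
$$D=f^*\delta+A,\qquad A=\sum a_iF_i\quad(0\leq a_i<m_i),$$
where $\delta$ is an effective divisor on $B$. If $n=\deg\delta$, then $x=n+\sum a_i/m_i$.

For fixed $n$ and $A$, the relative divisor $\calD=f^*\Delta+A$ on $X\times B^{(n)}$ defines a morphism
$$\iota:B^{(n)}\longrightarrow\Div_{xF}(X).$$
It is injective on closed points. For a given $x$, the images of these finitely many morphisms are closed and disjoint, and they cover $\Div_{xF}(X)$. So they are the underlying sets of its connected components.

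Next we determine the scheme structure and the sheaf $\Ob$. The quotient $\calO_X(A)/\calO_X$ has a filtration with graded pieces $\calO_{F_i}(jF_i)$, $1\leq j\leq a_i$. By Proposition \ref{tame} (ii), (iii), these sheaves have no cohomology. Hence $Rf_*\calO_X\to Rf_*\calO_X(A)$ is an isomorphism. By the projection formula, the second map in
$$\calO\longrightarrow\calO(f^*\Delta)\longrightarrow\calO(\calD)$$
also becomes an isomorphism after applying $Rf_*$. Here we write $f$ for $f\times{\rm id}$ as well. Taking cones, we obtain
$$Rf_*\calO_\calD(\calD)\cong Rf_*\calO_X\otimes^{\bf L}\calO_\Delta(\Delta).$$
The cohomology sheaves $\calO_B$ and $L^{-1}$ of $Rf_*\calO_X$ are invertible, and $\rho$ is finite. Therefore
\begin{equation}\label{direct}
\pi_*\calO_\calD(\calD)\cong\rho_*\calO_\Delta(\Delta),\qquad
R^1\pi_*\calO_\calD(\calD)\cong\rho_*\big(L^{-1}\otimes\calO_\Delta(\Delta)\big).
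\end{equation}
Both sheaves are locally free of rank $n$, so their formation commutes with base change.

At a point $\delta$, the first isomorphism is the pull-back $H^0(\calO_\delta(\delta))\to H^0(\calO_D(D))$, which is the tangent map of $\iota$. Thus $\iota$ is a closed immersion, and $\Div_{xF}(X)$ has tangent spaces of dimension $n$ along its image. Hence $\iota$ is an isomorphism onto a connected component, and Lemma \ref{euler} applies.

The dualizing sheaf of $\rho$ is $\omega_B\otimes\calO_\Delta(\Delta)$. By duality, (\ref{direct}) gives
$$\Ob^\vee\cong(\omega_B\otimes L)^{[n]}.$$
Since $\deg(\omega_B\otimes L)=d$, Lemmas \ref{euler} and \ref{binomial} show that the component contributes $(-1)^n\binom dn$. Summing over $n$ and $A$, we get
$$Z(X,F;q)=\Big(\sum_{n\geq0}(-1)^n\binom dn q^n\Big)\prod_{i=1}^k\Big(\sum_{a=0}^{m_i-1}q^{a/m_i}\Big),$$
which is (\ref{formula}).
\end{proof}

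\begin{lemma}\label{unique}
A finite product $\prod_{x\in{\bf Q},\,x>0}(1-q^x)^{e_x}$ with $e_x\in{\bf Z}$ determines the exponents $e_x$.
\end{lemma}

\begin{proof}
It suffices to show that the product equals $1$ only if all $e_x$ vanish. If $x$ is the smallest index with $e_x\neq0$, then the coefficient of $q^x$ is $-e_x\neq 0$.
\end{proof}

We can now prove the central result.

\begin{theorem}\label{main}
Let $X$ and $X'$ be minimal surfaces of Kodaira dimension one without wild fibers, over algebraically closed fields of any characteristics. If they are deformation equivalent over ${\bf Z}$, then they have the same type $(g,\chi;m_1,\ldots,m_k)$.
\end{theorem}

\begin{proof}
By Proposition \ref{minimal}, $X$ and $X'$ are joined by a chain of specializations, generizations and changes of ground field in which all the surfaces are minimal of Kodaira dimension one. We apply Proposition \ref{invariance} to the relative canonical bundle at each step, and obtain
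$$Z(X,K_X;q)=Z(X',K_{X'};q).$$
By (\ref{dr}), (\ref{scale}) and Proposition \ref{series},
$$Z(X,K_X;q)=\big(1-q^{1/r}\big)^{d+k}\prod_{i=1}^k\big(1-q^{1/(rm_i)}\big)^{-1}.$$
Here $d+k\geq r>0$, and $1/(rm_i)\neq1/r$ for all $i$. Hence, in the notation of Lemma \ref{unique}, $x=1/r$ is the only index with $e_x>0$. For each $m\geq 2$, the number of fibers of multiplicity $m$ is $-e_{1/(rm)}$. Thus the series determines $r$, the multiplicities $m_i$, and $d=e_{1/r}-k$. Since $\chi(X)=\chi(X')$, the genera of the base curves also agree.
\end{proof}

\begin{remark}\label{enriques}
The mechanism is easy to see on an Enriques surface $S$ in characteristic 2 which is singular or supersingular. Let $2G$ be the unique multiple fiber of a genus one fibration on $S$. By Liedtke \cite{L}, $S$ is a specialization of an Enriques surface $X$ in characteristic 0. Since $\Num(X)$ is unimodular of rank 10, we have $\Num(X)=\Num(S)$. The class of $G$ is primitive, isotropic and nef on $X$, so it is the class of a half fiber. Propositions \ref{invariance} and \ref{series} give
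$$Z(S,G;q)=\frac{(1+q)^2}{1-q^2}=1+2q+2q^2+\cdots.$$
The scheme $\Div_G(S)$ has only one point. It has the expected dimension $\chi(\calO_G(G))=0$, so the Koszul complex has no higher homology and $I(S,G)$ is its length. Thus the point has length two, and it accounts for both half fibers on $X$.
\end{remark}

\section{Complex surfaces with the same reduction}\label{sec5}

Throughout this section, $X$ and $X'$ are complex projective surfaces which are deformation equivalent over ${\bf Z}$. By section \ref{sec2} they have the same $\kappa$, $\chi$, $K^2$ and Betti numbers. Hence they have the same $p_g=\chi-1+b_1/2$. If $\kappa\geq0$, then their minimal models are deformation equivalent over ${\bf Z}$. Comparing $K^2$, we see that $X$ and $X'$ are obtained from these models by the same number of blow-ups. We refer to \cite{BHPV} for the classification of complex surfaces.

\subsection{Plurigenera}
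We first treat the one case of Kodaira dimension zero in which the Betti numbers do not determine the plurigenera.

\begin{lemma}\label{bielliptic}
If $X$ and $X'$ are bielliptic, then $K_X$ and $K_{X'}$ have the same order.
\end{lemma}

\begin{proof}
We may join $X$ and $X'$ through minimal surfaces with $\kappa=0$ and $b_1=b_2=2$. Such a surface maps onto an elliptic curve, so it has Picard number 2.

Consider a specialization between two of these surfaces. After a finite extension of $R$, a basis of $\Num(X_\eta)$ comes from line bundles on $\calX$, since $\calX$ is regular. This gives an isometry $\Num(X_\eta)\otimes{\bf Q}\cong\Num(X_0)\otimes{\bf Q}$, which preserves $I$ by Proposition \ref{invariance}. Composing such isometries, we obtain an isometry $\Num(X)\otimes{\bf Q}\cong\Num(X')\otimes{\bf Q}$ preserving $I$.

The isotropic classes on $X$ are the multiples of the fibers of its two elliptic fibrations. The Albanese fibration has $g=1$ and no multiple fibers, so its series (\ref{formula}) is $1$. The other fibration has $g=0$, and its multiplicities are
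$$(2,2,2,2),\quad(3,3,3),\quad(2,4,4)\quad\text{or}\quad(2,3,6)$$
according as $K_X$ has order $2$, $3$, $4$ or $6$. Its series is
$$(1-q)^{k-2}\prod_{i=1}^k(1-q^{1/m_i})^{-1},\qquad k-2>0.$$
Negative multiples of a fiber have series $1$. So the nonzero isotropic classes $\beta$ with $Z(X,\beta;q)\neq1$ are exactly the positive multiples of the fiber of the second fibration. For each of them, $Z(X,\beta;q)$ determines the $m_i$, as in the proof of Theorem \ref{main}.
\end{proof}

\begin{theorem}\label{pluri}
Complex projective surfaces which are deformation equivalent over ${\bf Z}$ have the same plurigenera $P_n$ for all $n\geq1$. In particular, all projective liftings of a given surface in characteristic $p$ have the same plurigenera.
\end{theorem}

\begin{proof}
We already know that $P_1(X)=P_1(X')$. So we may assume that $n\geq2$, that $\kappa\geq0$, and that $X$ and $X'$ are minimal.

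If $\kappa=2$, then $P_n=\chi+\binom n2K^2$.

If $\kappa=0$, then $P_n$ is determined by the order of $K$. The $K3$, Enriques, abelian and bielliptic surfaces are distinguished by $b_2$. The order is $1,2,1$ in the first three cases, and the last case is Lemma \ref{bielliptic}.

Let $\kappa=1$. By Proposition \ref{tame} (i), $P_n$ is the dimension of the space of sections of a line bundle on $B$ of degree
$$\delta_n=nd+\sum_{i=1}^k\Big\lfloor\frac{n(m_i-1)}{m_i}\Big\rfloor.$$
If $g=0$, then $P_n=\max(0,\delta_n+1)$. Suppose that $g\geq1$. We have $\chi\geq0$, and in the case $g=1$ the inequality $r>0$ implies $\chi>0$ or $k>0$. Hence $\delta_n\geq2d+k>2g-2$, and so $P_n=\delta_n+1-g$. In both cases $P_n$ depends only on the type, and Theorem \ref{main} applies.
\end{proof}

\subsection{Deformation types}
We use the deformation classification of complex elliptic surfaces.

\begin{prop}\label{classification}{\rm (see Friedman and Morgan \cite{FM1}, Chapter I, Theorem 7.6)}
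Two relatively minimal complex elliptic surfaces of the same type $(g,\chi;m_1,\ldots,m_k)$ with $\chi>0$ are deformation equivalent.
\end{prop}

\begin{theorem}\label{defo}
Let $X$ and $X'$ be complex projective surfaces which are deformation equivalent over ${\bf Z}$. Assume that one of the following holds.
\begin{itemize}
\item[$({\rm i})$] $\kappa(X)=-\infty$.
\item[$({\rm ii})$] $X$ is birational to an abelian surface.
\item[$({\rm iii})$] $\kappa(X)\in\{0,1\}$ and $\chi(X)\neq0$.
\end{itemize}
Then $X$ and $X'$ are deformation equivalent as complex manifolds. In particular they are orientedly diffeomorphic and have isomorphic fundamental groups.
\end{theorem}

\begin{proof}
Let $\kappa=-\infty$. The deformation type is determined by $b_1$ and $b_2$, except when $b_2=2$. In that case $X$ is a ${\bf P}^1$-bundle over a curve, and there are two deformation types, distinguished by the parity of the lattice $\Num(X)$. In every characteristic, a surface with $\kappa=-\infty$ and $b_2=2$ is a ${\bf P}^1$-bundle, and its lattice is unimodular of rank 2. So for a specialization of such surfaces, the isometric embedding $\Num(X_\eta)\to\Num(X_0)$ is an isomorphism. Hence the parity is preserved.

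Let $\kappa\geq0$. Since $X$ and $X'$ are obtained from their minimal models by the same number of blow-ups, we may assume that they are minimal. The $K3$, Enriques and abelian surfaces each form a single deformation class, and these classes are distinguished by $b_2$. If $\kappa=1$, the assertion follows from Theorem \ref{main} and Proposition \ref{classification}.
\end{proof}

\begin{remark}
The Dolgachev surfaces, of type $(0,1;m,n)$ with coprime $m,n\geq 2$, are all homeomorphic. The same is true of the surfaces of type $(0,2;m,n)$ with coprime odd $m,n\geq 3$, which are homeomorphic to a $K3$ surface (see \cite{FM1}). So the result of Joe and Kim \cite{JK} does not separate the members of either collection. By Theorem \ref{main}, members with different $\{m,n\}$ have no common smooth reduction, even at a prime dividing $mn$.
\end{remark}

\appendix
\section{Liftings with different fundamental groups}\label{app}

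We show that the condition $\chi\neq0$ in Theorem \ref{defo} (iii) is necessary. The construction combines two known ingredients: wild fibers obtained from Artin--Schreier covers, as in Katsura and Ueno \cite{KU}, and the reduction of quotients of Fermat curves, as in Coleman and McCallum \cite{CM}.

\begin{theorem}\label{example}
For every prime $p\geq7$, there is a minimal surface over $\overline{\bf F}_p$ with $\kappa=1$ and $\chi=0$ which has two projective liftings with non-isomorphic topological fundamental groups.
\end{theorem}

\begin{proof}
Let $R$ be a sufficiently large finite extension of the ring of Witt vectors of $\overline{\bf F}_p$, containing a primitive $p$-th root of unity $\zeta$. Put $\lambda=\zeta-1$. For $a=1,2$, put $x_a=a/(a+1)$ and consider the smooth projective curve
$$C_a:\quad y^p=\frac{x^a(1-x)}{x_a^a(1-x_a)}$$
of genus $(p-1)/2$, with the automorphism $\sigma:y\mapsto\zeta y$.

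The right hand side has the form $1+c(x-x_a)^2+\cdots$ with coefficients in $R$, and $c=-(a+1)^3/(2a)$ is a unit. Choose $\varepsilon\in R$ with $c\varepsilon^2=\lambda^p$, and substitute $x=x_a+\varepsilon z$, $y=1+\lambda w$. After subtracting $1$ and dividing by $\lambda^p$, the equation reduces to
$$w^p-w=z^2,$$
and $\sigma$ reduces to $w\mapsto w+1$. This curve also has genus $(p-1)/2$. Hence the stable model $\mathcal C_a$ of $C_a$ is smooth, and its special fiber, together with the action of $\sigma$, does not depend on $a$.

Let $\mathcal E$ be an elliptic curve over $R$ with ordinary reduction, and let $P\in\mathcal E(R)$ be a point of order $p$ with nonzero reduction. The automorphism $(e,u)\mapsto(e+P,\sigma u)$ generates a free action of ${\bf Z}/p{\bf Z}$ on $\mathcal E\times_R\mathcal C_a$. The quotient $\calX_a$ is smooth and projective over $R$, and its special fiber does not depend on $a$. Its fibers are minimal surfaces with $\kappa=1$ and $\chi=0$.

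Fix an embedding $R\subset{\bf C}$. Write $\mathcal E({\bf C})={\bf C}/\Lambda$, and let $v/p$ represent $P$, where $v\in\Lambda\setminus p\Lambda$. The cover $C_a\to{\bf P}^1$ is branched at $0,1,\infty$. It corresponds to a homomorphism $\varphi_a$ from the hyperbolic triangle group
$$\Gamma=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1^p=\gamma_2^p=\gamma_3^p=\gamma_1\gamma_2\gamma_3=1\rangle$$
to ${\bf Z}/p{\bf Z}$, whose values on the $\gamma_i$ form a nonzero multiple of $(a,1,-a-1)$. The fundamental group of $\calX_a({\bf C})$ is
$$\Pi_a=\{(t,\gamma)\in{\bf C}\times\Gamma\ :\ t\equiv\varphi_a(\gamma)\,v/p \pmod\Lambda\}.$$

The center of $\Pi_a$ is $\Lambda$, and the quotient by the center is $\Gamma$. For an element $\gamma\in\Gamma$ of order $p$, the $p$-th power of a lift of $\gamma$ to $\Pi_a$ is well defined in $\Lambda/p\Lambda$. We denote it by $\tau(\gamma)$; it equals $\varphi_a(\gamma)v$.

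Call a triple of elements of order $p$ in $\Gamma$ {\it balanced} if their images in $\Gamma^{\rm ab}\cong({\bf Z}/p{\bf Z})^2$ span three distinct lines and have sum zero. Every element of order $p$ in $\Gamma$ is conjugate to a power of some $\gamma_i$. Therefore, up to reordering and conjugating each entry, the balanced triples are the triples $(\gamma_1^s,\gamma_2^s,\gamma_3^s)$ with $s$ prime to $p$.

Both $\tau$ and the notion of a balanced triple depend only on the abstract group $\Pi_a$. For $a=1$, the values of $\tau$ on a balanced triple are proportional to $(1,1,-2)$, so two of them coincide. For $a=2$, they are proportional to $(2,1,-3)$, so they are distinct because $p\geq7$. Hence $\Pi_1\not\cong\Pi_2$.
\end{proof}

\begin{remark}
Both liftings have type $(0,0;p,p,p)$, in accordance with Theorem \ref{main}. The elliptic fibration on their common reduction has a single multiple fiber, which is wild.
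\end{remark}

\end{document}
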